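\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\mad}{\operatorname{mad}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\load}{\operatorname{load}}

\title{Acyclic edge colourings with $\Delta$ colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A proper edge colouring is acyclic if no cycle uses only two colours. We prove that a graph of large maximum degree $\Delta$ has an acyclic edge colouring with exactly $\Delta$ colours, unless it contains a subgraph of average degree $(1-o(1))\Delta$. Thus, for large $\Delta$, the acyclic edge colouring conjecture holds for every graph without such a subgraph. No assumption on the girth is needed.
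\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple. A proper edge colouring of $G$ is \emph{acyclic} if any two colour classes together form a forest. The \emph{acyclic chromatic index} $a'(G)$ is the least number of colours in such a colouring. Fiam\v{c}\'ik~\cite{F} and Alon, Sudakov and Zaks~\cite{ASZ} conjectured that $a'(G)\le\Delta+2$ for every graph of maximum degree $\Delta$.

The first linear bound, $64\Delta$, is due to Alon, McDiarmid and Reed~\cite{AMR}. The constant was lowered to $16$ in~\cite{MR}, to $9.62$ in~\cite{NPS}, to $4$ in~\cite{EP} and to $3.569$ in~\cite{FLP}. Recently, Kirousis, Livieratos and Singh~\cite{KLS} obtained $3.142(\Delta-1)+1$.\footnote{The preprint~\cite{Shen} claims the bound $\Delta+o(\Delta)$. Its induction treats $a'$ as subadditive over edge-disjoint subgraphs, which overlooks cycles that alternate between the two subgraphs.}

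More is known when short cycles are excluded. The conjecture holds if the girth is at least $C\Delta\log\Delta$~\cite{ASZ}. For large $\Delta$ and girth at least a constant depending on $\eps$, Bernshteyn~\cite{B} proved the bound $(2+\eps)\Delta$. Cai, Perarnau, Reed and Watts~\cite{CPRW} improved this to $(1+\eps)\Delta$ using Kahn's iterative colouring procedure~\cite{K}, and they observed that removing the dependence of the girth on $\eps$ would probably need a different approach.

A second line of work concerns graphs with few edges. We have $a'(G)\le\Delta+1$ for $2$-degenerate graphs~\cite{BC}, and $a'(G)\le\lceil(d+1)\Delta/2\rceil+1$ for $d$-degenerate graphs~\cite{ABHK}. Cranston~\cite{C} proved that $a'(G)=\Delta$ for planar graphs of large maximum degree.

We determine $a'(G)$ exactly under a much weaker hypothesis. Let $\rho(G)$ be the largest eigenvalue of the adjacency matrix. It is always at most $\Delta$, with equality precisely when some component is $\Delta$-regular.

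\begin{thm}\label{thm:main}
For every $0<\alpha<1/2$ there is a $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$. If $G$ has maximum degree at most $\Delta$ and
$$\rho(G)\le\bigl(1-e^{-(\log\Delta)^\alpha}\bigr)\Delta,$$
then $a'(G)\le\Delta$.
\end{thm}

Let $\mad(G)$ be the largest average degree of a subgraph of $G$. The theorem gives a bound valid for all graphs.

\begin{cor}\label{cor:mad}
For every $\eps>0$ there is a $C$ such that every graph satisfies
$$a'(G)\le\max\bigl\{\Delta(G),\ (1+\eps)\mad(G)+C\bigr\}.$$
\end{cor}

So $a'(G)=\Delta$ as soon as $\Delta\ge(1+\eps)\mad(G)+C$. This is asymptotically best possible, since a $\Delta$-regular graph with $\Delta\ge2$ needs at least $\Delta+1$ colours. In particular, $d$-degenerate graphs with $\Delta\ge(2+o(1))d$ have $a'(G)=\Delta$, which asymptotically matches Vizing's condition $\Delta\ge2d$ for ordinary edge colourings~\cite{V}. Since $\mad(G)\le\Delta$, the corollary also gives the bound $(1+\eps)\Delta+C$ of~\cite{CPRW} with no girth assumption. The conjecture itself remains open for graphs with an almost $\Delta$-regular subgraph.

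There are two obstacles. In a dense graph, a random colouring has too many short bicoloured cycles. We suppress them by a geometric rule that restricts the colours of each edge. Moreover, a vertex of degree $\Delta$ has no spare colour, so no error can be left uncorrected. We use the bound on $\rho(G)$ to carry errors away to vertices of smaller degree.

Several ingredients are borrowed. Multiplicatively updated colour weights appear in online edge colouring~\cite{CPW,BSVW}. Treating forbidden cycles as conflicts follows the work on conflict-free hypergraph matchings~\cite{DP,GJKKL}. Our form of the Local Lemma combines an estimate of Haeupler, Saha and Srinivasan~\cite{HSS} with the control of conditional expectations used by Molloy and Reed~\cite{MR}.

\section{Reduction to graphs with a height function}

Fix $\alpha$, let $\Delta$ be large, and put $m=\lceil e^{2(\log\Delta)^\alpha}\rceil$.

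\begin{prop}\label{prop:height}
By attaching pendant edges, a graph as in Theorem~\ref{thm:main} can be extended to one in which every vertex is a leaf or has degree $\Delta$, and which has a real function $h$ on its vertices such that $|h(v)-h(w)|\le1$ for every edge $vw$ and
\begin{equation}\label{eq:drift}
\sum_{w\in N(v)}\bigl(h(v)-h(w)\bigr)\ge\Delta/m\qquad\text{for every $v$ of degree $\Delta$.}
\end{equation}
\end{prop}

\begin{proof}
Let $A$ be the adjacency matrix, let $\rho'=(1-\frac12e^{-(\log\Delta)^\alpha})\Delta$, and let $\psi=\sum_{j\ge0}(A/\rho')^j\one$. Then $\psi$ is positive and $A\psi\le\rho'\psi$. Hence $h=\log\psi/\log\Delta$ changes by at most $1$ along each edge. As $\log(1/x)\ge1-x$, the sum in~\eqref{eq:drift} is at least $(d(v)-\rho')/\log\Delta$. Attach $\Delta-d(v)$ leaves of height $h(v)-1$ to each $v$. The sum becomes at least $(\Delta-\rho')/\log\Delta\ge\Delta/m$.
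\end{proof}

From now on $G$ denotes the extended graph, and its vertices of degree $\Delta$ are called \emph{inner}. For an edge $vw$, let $f(v,w)=h(v)-h(w)$ if this is at least $1/(10m)$, and let $f(v,w)=0$ otherwise. Then $0\le f\le1$, and every inner vertex $v$ satisfies
\begin{equation}\label{eq:flow}
\sum_{w\in N(v)}f(v,w)-\sum_{w\in N(v)}f(w,v)\ge0.9\Delta/m.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:mad}]
Let $D$ be the integer part of the stated bound and let $d=\lceil\mad(G)/2\rceil$. We may assume $d\ge1$. For large $C$, the ratio $d/D$ is at most a constant less than $1/2$. By Hakimi's theorem~\cite{Hak}, $G$ has an orientation with outdegrees at most $d$. Following Hayes~\cite{Hay}, put $s=\sqrt{(D-d)/d}$ and sum $2x_ux_v\le sx_u^2+x_v^2/s$ over all arcs $uv$. This gives $\rho(G)\le2\sqrt{d(D-d)}$, so Theorem~\ref{thm:main} applies with $D$ in place of $\Delta$.
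\end{proof}

\section{Outline of the proof of Theorem~\ref{thm:main}}\label{sec:outline}

We split the colours into palettes and assign each edge to a palette, in a way that makes short bicoloured cycles rare. We then sweep through $G$ in order of decreasing height. Each step colours all remaining edges at a sparse set of vertices, by matching their uncoloured edges to their free colours. The matchings are guided by an exact fractional colouring. Rounding errors are sent downhill, where~\eqref{eq:flow} dilutes them.

\paragraph{Parameters.}
We write $O^*(x)$ for a quantity of absolute value at most $m^Cx$, where $C$ is an absolute constant. Put $L=m^4$. Choose the integers $1/\delta,\ k,\ g,\ 1/\eta,\ r$ in this order, each a sufficiently large fixed power of its predecessor (up to a factor $2$, so that $r$ is prime). Put $n=\lceil4\log r\rceil$ and $M=L^{10n}$. Choose $N,R,K$ in the same way, starting from $M$. All these numbers are at most $\exp(O(\log^2m))=\Delta^{o(1)}$. Finally, let
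$$b=\frac{\Delta}{rN}=\Delta^{1-o(1)},\qquad \Lambda=\Delta^{31L}.$$

\paragraph{Kernels.}
For functions $\kappa,\kappa'$ on the square of a probability space, define
$$I_\ell(\kappa,\kappa';X_0,X_0')=\int\prod_{p=1}^{\ell-1}\kappa(X_p,X_p')\prod_{p=0}^{\ell-1}\kappa'(X_{p+1},X_p').$$
Here $X_\ell=X_0$, and we integrate over $X_p,X_p'$ for $1\le p<\ell$. This measures the ways of completing one edge to an alternating $2\ell$-cycle. For constant kernels it equals $1$. The first lemma makes it small on average.

\begin{lem}\label{lem:kernels}
Let $\Omega=(\mathbb R/\mathbb Z)^{2n}$. There are measurable functions $\kappa_1,\dots,\kappa_N:\Omega^2\to[0,M]$, each with integral $1$ in either variable, and a set of \emph{good} pairs whose complement has measure at most $\Delta^{-40L}$, such that every good pair $(X,X')$ satisfies
\begin{enumerate}[({A}.1)]
\item $\bigl|\sum_i\kappa_i(X,X')-N\bigr|\le N/r$, and
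\item $\sum_jI_\ell(\kappa_i,\kappa_j;X,X')\le N/r$ whenever $\kappa_i(X,X')>0$ and $2\le\ell\le L$.
\end{enumerate}
\end{lem}

\paragraph{The design.}
As $r$ is an odd prime, the complete graph on $[r+1]$ decomposes into perfect matchings $\mathcal M_1,\dots,\mathcal M_r$, any two of which form a Hamilton cycle~\cite{Kot}. A \emph{type} is a pair $\tau=(s,i)\in[r]\times[N]$. Partition the $\Delta$ colours into palettes $P_\tau$ of size $b\pm1$. The type of a colour is that of its palette.

Give each vertex $v$ a \emph{point} $X_v\in\Omega$, a \emph{class} $z_v\in[r+1]$ and an \emph{index} in $[R]$, all uniform and independent. These form its \emph{label}. Suppose $vw$ is an edge with $z_v<z_w$ and $z_vz_w\in\mathcal M_s$, and that $(X_v,X_w)$ is good. Then $vw$ independently receives the type $(s,i)$ with probability proportional to $\kappa_i(X_v,X_w)$. All other edges are untyped. The labels and the types form the \emph{design}.

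An \emph{item} is a pair $j=(e,c)$ of an edge and a colour, and a \emph{slot} is a pair $(v,c)$ of a vertex and a colour. The item $(vw,c)$ lies in the slots $(v,c)$ and $(w,c)$. A set of items is \emph{proper} if no two share an edge or a slot. We identify such sets with proper partial colourings. For $j=(vw,c)$, let $\bar x_j=1/b$ if $vw$ has the type of $c$, and $\bar x_j=0$ otherwise. Also let
$$o_j=\begin{cases}\eta\,(f(v,w)+f(w,v))/\Delta&\text{if $vw$ is typed,}\\ k/\Delta&\text{if $z_v=z_w$,}\\0&\text{otherwise.}\end{cases}$$
The numbers $o_j$ will be used to precolour a few edges.

\paragraph{The sweep.}
The \emph{level} of $v$ is $\lfloor10m\,h(v)\rfloor$. List the triples (level, class, index) in order of decreasing level, and let $\Sigma_t$ be the set of inner vertices with the $t$-th triple. No typed edge lies inside $\Sigma_t$.

We start with a partial colouring $\phi_1$ that colours all untyped edges. Let $G_\tau$ consist of the edges of type $\tau$ that $\phi_1$ leaves uncoloured. Step $t$ extends $\phi_t$ to $\phi_{t+1}$ by giving each uncoloured edge at $\Sigma_t$ a colour of its type. At that time the vertices of $\Sigma_t$ are \emph{active}, and those of $\Sigma_t\cup\Sigma_{t+1}\cup\cdots$ are \emph{pending}.

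We maintain numbers $W_v(c)$ and $\omega(e,c)$. For an uncoloured edge $vw$ and a colour $c$ of its type, they define the weight
$$x(vw,c)=\omega(vw,c)\,W_v(c)\,W_w(c).$$
All other items have weight $0$. For a leaf, $W_v(c)=1$. For a pending vertex, $W_v(c)=0$ if $c$ is used at $v$, and $W_v(c)\ge1$ if $c$ is free at $v$. Once $v$ is active, its values are frozen.

\medskip\noindent\textbf{Property P($t$).} The colouring $\phi_t$ is proper and acyclic, and the following hold.
\begin{enumerate}[({P}.1)]
\item The weights $x$ sum to $1$ on each uncoloured edge, and in each free slot of a pending vertex.
\item $|b\,\omega(e,c)-1|\le\sqrt\delta$ for all uncoloured $e$ and all $c$ of its type.
\item Let $u$ be pending and let $C\subseteq P_\tau$ have size $1$ or $2$. Let $a(w)$ be $f(u,w)$, or $f(w,u)$, or the indicator that $w$ is a leaf or belongs to a later step than $u$. Then
$$\sum_{w:\,uw\in G_\tau}a(w)\prod_{c\in C}W_w(c)=\sum_{w:\,uw\in G_\tau}a(w)\pm\sqrt\delta\,b.$$
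\end{enumerate}

An item is \emph{available} if it has positive weight and its edge has an active end. A vertex is \emph{relevant} if it is active or is joined to an active vertex by an uncoloured edge. If $c$ is free at $u$ and $d\ne c$, the \emph{$(c,d)$-arm} at $u$ is the maximal path from $u$ coloured $d,c,d,\dots$ in $\phi_t$. It is \emph{long} if it has at least $L$ edges. It is \emph{special} if it is long, or if it has at least one edge and ends at an active vertex.

A \emph{conflict} is a proper set $J$ of available items which, together with some items of $\phi_t$, forms a bicoloured cycle. It is \emph{simple} if its one or two items share an active vertex and the cycle can be chosen with fewer than $L$ other edges.

\medskip\noindent\textbf{Property Q($t$).}
\begin{enumerate}[({Q}.1)]
\item Each relevant vertex has at most $\sqrt\Delta$ long arms.
\item For each free slot $(u,c)$ of a relevant vertex, the $(c,d)$-arm at $u$ is special for at most $\Delta/\sqrt R$ colours $d$.
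\item For each free slot $(u,c)$ of an active vertex and each $d$, at most $b/\sqrt R$ available items $(uw,c)$ have a special $(c,d)$-arm at $w$.
\item The sum of $b^{-|J|}$ over the simple conflicts with an item on a given edge, or in a given slot, is at most $\sqrt\eta$. For a slot of a non-active vertex it is at most $\sqrt\eta/R$.
\end{enumerate}

\paragraph{Statistics.}
We obtain Q($t$) from high moments. Let $u$ be a vertex whose level is within $10m$ of the level of step $t$. A \emph{statistic} for step $t$ with \emph{root} $u$ is a sum
$$Z=\sum_i a_i\,\one[S_i\subseteq\phi_t].$$
Here each $S_i$ is a fixed proper set of at most $K(L+1)$ items within distance $L+2$ of $u$, and $a_i\ge0$ depends only on the design within that distance.

Let $\exc(S)=\sum_v\max\{d_S(v)-2,0\}$, where $d_S(v)$ is the number of items of $S$ at $v$. Call an edge \emph{high} if it has an end of height at least $h(u)-2$. Every edge coloured in steps $1,\dots,t-1$ is high. The \emph{forecast} of $Z$ is the following expectation over the design:
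$$\hat Z=\E\sum_i a_i\,k^{3\exc(S_i)}\prod_{j\in S_i}(1+L^{-2})\bigl(o_j+\bar x_j\one[\text{the edge of $j$ is high}]\bigr).$$

\begin{lem}\label{lem:stats}
There is a family of statistics, at most $\Delta^4$ with any given root, such that Q($t$) holds whenever $Z\le2^K\hat Z$ for all its statistics for step $t$.
\end{lem}

\begin{lem}\label{lem:sweep}
For any family of statistics with at most $\Delta^4$ at each root, the design and the colourings $\phi_1,\phi_2,\dots$ can be chosen so that the following holds for every $t$. If Q($1$),\,\dots,\,Q($t-1$) hold, then P($t$) holds, and $Z\le2^K\hat Z$ for every statistic for step $t$.
\end{lem}

We prove these three lemmas in the next three sections.

\section{Proof of Lemma~\ref{lem:kernels}}

We first work on $(\mathbb R/\mathbb Z)^2$. Put $\sigma=L^{-5}$, $\beta=1/(4L)$ and $e(y)=\exp(2\pi iy)$. Let $\nu$ be the density of the uniform distribution on $[-\sigma/2,\sigma/2]$ modulo $1$. For $\xi$ on the unit sphere of $\mathbb C\times\mathbb R$ and $U\in\mathbb C$, write $\xi\cdot U$ for the inner product of $\xi$ with $(U,0)$. By Archimedes' theorem, if $\xi$ is uniform then $\xi\cdot U$ is uniform on $[-|U|,|U|]$. For $a\in[0,1)$ define
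$$\kappa_{a,\xi}\bigl((x,y),(x',y')\bigr)=\nu(y'-y-a)\;\nu\bigl(x'-x-\beta a-\tfrac12\,\xi\cdot e(y)\bigr).$$
This is at most $L^{10}$ and has integral $1$ in either variable. Its mean over uniform $(a,\xi)$ is $1$ at every pair, because $\frac12\xi\cdot e(y)$ is uniform modulo $1$.

\medskip\noindent\textbf{Claim.} \emph{If $\kappa_{a,\xi}(X_0,X_0')>0$, $2\le\ell\le L$ and $(a',\xi')$ is uniform, then}
$$\E\,I_\ell(\kappa_{a,\xi},\kappa_{a',\xi'};X_0,X_0')\le0.6.$$

Write $X_p=(x_p,y_p)$, let $\theta=a-a'\in(-1,1)$, and let $U=\sum_{p=0}^{\ell-1}e(y_p)$. If the factors in $y$ are all non-zero, then $y_{p+1}-y_p$ is within $\sigma$ of $\theta$ modulo $1$. As $y_\ell=y_0$, there is an integer $q$ with $|\theta-q/\ell|\le\sigma$, and
\begin{equation}\label{eq:U}
\Bigl|U-\sum_{p=0}^{\ell-1}e(y_0+pq/\ell)\Bigr|\le4\pi\ell^2\sigma\le13L^{-3}.
\end{equation}
If the factors in $x$ are also non-zero, the alternating sum of their arguments shows that
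\begin{equation}\label{eq:close}
\beta\ell\theta+\tfrac12(\xi-\xi')\cdot U\quad\text{is within $\ell\sigma$ of an integer.}
\end{equation}

Suppose that $\ell\nmid q$. The sum in~\eqref{eq:U} vanishes, so $|U|\le13L^{-3}$. But $1/(8L)\le|\beta\ell\theta|\le1/4$, which contradicts~\eqref{eq:close}. So this case contributes nothing.

Suppose that $\ell\mid q$. Then $a'$ is within $\sigma$ of $a$ modulo $1$, and $\ell-13L^{-3}\le|U|\le\ell$. Fix $a'$ and the $y$-coordinates. Integrating over the $x$-coordinates gives the convolution $\nu^{*(2\ell-1)}$, evaluated at $\frac12\xi'\cdot U$ plus a term independent of $\xi'$. Modulo $1$, the variable $\frac12\xi'\cdot U$ has density at most $\ell/|U|\le1.1$. So the mean over $\xi'$ is at most $1.1$. Integrating over the $y$-coordinates now gives $\nu^{*(2\ell-1)}$, evaluated at $\ell a'$ plus a constant. Since $a'$ is confined to an arc of length $2\sigma<1/\ell$, the integral over $a'$ is at most $1/\ell$. The total is at most $1.1/\ell\le0.6$, proving the claim.

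\medskip
Now let $\kappa_1,\dots,\kappa_N$ be independent, each a tensor product of $n$ independent random kernels of this form. They are bounded by $M$ and have mean $1$ at every pair. Also $I_\ell(\kappa_i,\kappa_j;X,X')\le M$: bound one factor by $M$ and integrate out the others. Given $\kappa_i$ with $\kappa_i(X,X')>0$, the terms with $j\ne i$ are independent, with mean at most $0.6^n\le r^{-2}$.

By Hoeffding's inequality, a fixed pair violates (A.1) or (A.2) with probability at most $3NL\exp(-N/(4r^2M^2))\le\Delta^{-40L}$. Fubini's theorem provides the required kernels.\qed

\section{Proof of Lemma~\ref{lem:stats}}

Each statistic will count ordered $K$-tuples of walks. A step of a walk is an item. It is either \emph{real}, in which case it belongs to the set $S$ that must lie in $\phi_t$, or \emph{virtual}, in which case it contributes the factor $\bar x_j$ to the coefficient. We keep only tuples for which $S$ is proper. We bound the forecast by summing over one step at a time, exposing labels and types as we reach them.

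\subsection{Weights of walks}

If the current vertex already has an item of $S$ of the required colour, a real step is forced to follow it. Such a step is \emph{old} and has weight $1$. Any other step is \emph{fresh} if it leads to an unvisited vertex, and is a \emph{collision} otherwise.

Let $j=(vw,c)$ with $c\in P_{(s,i)}$. By (A.1),
\begin{equation}\label{eq:kernel}
\Delta\,\E[\bar x_j+o_j\mid\text{labels}]\le(1+2/r)\,r\,\one[z_vz_w\in\mathcal M_s]\,\kappa_i(X_v,X_w)+k\,\one[z_v=z_w]+\eta,
\end{equation}
where the arguments of $\kappa_i$ are taken in the order of the classes. Averaged over the label of either end, the three terms are at most $1+2/r$, $k/r$ and $\eta$. So a fresh step to a given neighbour has expected weight at most $(1+2L^{-2})/\Delta$, of which at most $3\eta/\Delta$ comes from $o_j$.

Always $\bar x_j+o_j\le2/b$, and at most $K^2$ vertices are visited. So the collisions possible at any one step have total weight at most $\Delta^{-1+o(1)}$. A walk with $p$ collisions increases $\exc(S)$ by at most $2p+1$: once at its start, and once each on reaching and on leaving the visited part after a collision. We include the resulting powers of $k$ in the weight of the walk. This gives the first of three estimates, all conditional on what has been exposed.

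\medskip\noindent\textbf{(W.1)} \emph{The walks with a given start and a given sequence of at most $L+1$ colours, each marked real or virtual, have total weight at most $3k^3$. For $p=1,2$, those with at least $p$ collisions have total weight at most $\Delta^{-p+o(1)}$.}

\medskip\noindent\textbf{(W.2)} \emph{Consider the paths of $L$ real steps from a given vertex within distance $1$ of the root $u$, alternating between two given colours. Suppose that one of the colours has not been used before, or that we count only paths whose steps are all fresh. Then their total weight is at most $\Delta^{-3}$.}

\medskip
To see this, let $\Psi(v)=\exp\bigl(\max\{h(v)-h(u),-5\}/(2m)\bigr)$, and multiply the weight of each step $vw$ by $\Psi(w)/\Psi(v)$. This reduces the weight of a path by a factor of at most $2$. Consider the fresh steps from an inner vertex $v$. If $h(v)\ge h(u)-4$, then~\eqref{eq:drift} and $e^x\le1+x+x^2$ bound their total modified weight by $(1+2L^{-2})(1-1/(4m^2))$. Otherwise no edge at $v$ is high, and the total is $O(\eta)$. An old step is either the first step or directly follows a collision. Hence the total weight is $O(k^3)(1-1/(5m^2))^{L}\le\Delta^{-3}$.

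\medskip\noindent\textbf{(W.3)} \emph{Let $vw$ be an exposed edge with the type of $c$. Consider, for all $d\ne c$, the paths from $w$ to $v$ with colours $d,c,\dots,d$, with between $3$ and $L$ steps and with unvisited interior. Allow the first or the last step to be virtual. Their total weight is $O(k^9L^2\eta)$.}

\medskip
The closing step is the only collision, which accounts for $k^9$. There are at most $\Delta^{2\ell-2}$ paths of length $2\ell-1$. So it suffices to show that the composition of the $2\ell-1$ kernels~\eqref{eq:kernel}, averaged over $d$, is $O(L\eta)$. Expand each kernel into its three terms. Let $c$ and $d$ have types $(s,i)$ and $(s',i')$.
\begin{itemize}
\item If some step uses the third term, integrate from both ends towards it. The total is $O(L\eta)$.
\item If at least two steps use the second term, bound one of them by $k$ and integrate towards it. The total is $O(L^2k^2/r)\le\eta$.
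\item Suppose that exactly one step uses the second term and the others use the first. Then the classes trace a closed walk of odd length in the bipartite graph $\mathcal M_s\cup\mathcal M_{s'}$, which is impossible.
\item Suppose that all steps use the first term. The classes trace a closed alternating walk of length $2\ell<r+1$, so $s'=s$. This holds for about a $1/r$ fraction of the colours $d$, and averaging over the classes then gives a factor $O(r)$. The average of $I_\ell(\kappa_i,\kappa_{i'})$ over $i'$ is at most $1/r$ by (A.2). The total is $O(1/r)$.
\end{itemize}

\subsection{The four statistics}

In each case we find a number $T$ such that $\hat Z\le(T/8)^K$, while failure of the property forces $Z\ge(T/2)^K$.

\emph{(Q.1).} Count tuples of alternating paths of $L$ edges from $u$, each having a colour not used by the earlier ones. By (W.2), $\hat Z\le1$. The earlier paths exclude at most $4K^2$ pairs of colours, so we can take $T=\sqrt\Delta$.

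\emph{(Q.2).} Call a path \emph{marked} if it has $L$ edges, or if it has between $1$ and $L-1$ edges and its last vertex has the index of step $t$. Every special arm begins with a marked path. Count tuples of marked paths from $u$ with colours $d,c,\dots$, for distinct $d$. The last vertex of a short path is either new, and then has the right index with probability $1/R$, or else the path has a collision. So each path contributes at most $\Delta(3k^3L/R+\Delta^{-1+o(1)})$ to the forecast. Take $T=\Delta/\sqrt R$.

\emph{(Q.3).} Each walk consists of a virtual step $(uw,c)$ followed by a marked path from $w$ with colours $d,c,\dots$. We require these paths to be vertex-disjoint and to avoid $u$. Each walk contributes $O(k^3L/R)$ to the forecast. Among the $(c,d)$-arms at distinct vertices $w$, each meets at most one other, and at most one contains $u$. Take $T=1/\sqrt R$.

\emph{(Q.4).} Each walk is a cycle of length at most $L+1$, alternating between colours $c$ and $d$. It begins with a virtual step of colour $c$ on the given edge or in the given slot. One of the two adjacent steps may also be virtual. For a slot of a non-active vertex, we require the second vertex to have the index of step $t$. For an edge we require $c$ to be unused by the earlier cycles, and for a slot we require this of $d$.

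By (W.3), the cycles that meet no visited vertex, other than those of the given edge or slot, contribute $O(k^9L^2\eta)$. There is an extra factor $1/R$ when the index is prescribed. Consider any other cycle. If $d$ is unused, it has two collisions: one on first reaching a visited vertex, and one at its last step. Otherwise there are at most $2K$ choices of $d$, and the unused colour $c$ forces at least one collision. By (W.1), all these cycles contribute at most $\Delta^{-1+o(1)}$.

For the lower bound, fix one cycle for each simple conflict. A cycle through a given item is determined by its second colour. So on a given edge, the conflicts with a given $c$ have total weight at most $b^{-1}+\Delta b^{-2}$. In a given slot, those with a given $d$ have total weight at most $3/b$. The restriction to unused colours therefore removes weight at most $\Delta^{-1+o(1)}$. Take $T=\sqrt\eta$ or $T=\sqrt\eta/R$.

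Each root has $O(\Delta^2)$ statistics for each of $\Delta^{o(1)}$ steps. This proves the lemma.\qed

\section{Proof of Lemma~\ref{lem:sweep}}

\subsection{A form of the Local Lemma}

Consider finitely many independent random variables. Some sets $J$ of Bernoulli variables among them may be \emph{forbidden}, and $J$ \emph{occurs} if all its variables equal $1$. The \emph{load} of a set $Y$ of variables is
$$\load(Y)=\sum_{J\text{ forbidden},\ J\cap Y\ne\emptyset}2^{|J|}\Pr(J\text{ occurs}).$$
The load of a function is that of the set of variables on which it depends. A \emph{test} is a finite sum of non-negative functions.

\begin{lem}\label{lem:LLL}
Suppose that each variable has load at most $1/10$ and is involved in at most $\Delta^{10L}$ tests, and that each test involves at most $\Delta^{10L}$ variables. Then there is an outcome in which no forbidden set occurs, and every test $\Phi=\sum_iF_i$ satisfies
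$$\Phi\le\Lambda\sum_ie^{2\load(F_i)}\,\E F_i.$$
\end{lem}

\begin{proof}
The bad events are the occurrence of a forbidden set $J$, with parameter $\pi_J=2^{|J|}\Pr(J\text{ occurs})$, and the failure of a test, with parameter $\pi_\Phi=\Delta^{-30L}$. We show, by induction on the size of a family $\mathcal B$ of bad events, that each bad event $B$ has probability at most $\pi_B$ given that $\mathcal B$ is avoided.

Let $F\ge0$. Separate the events of $\mathcal B$ that share a variable with $F$ from the others, which are independent of $F$. The induction hypothesis gives
$$\E[F\mid\mathcal B\text{ avoided}]\le\E F\prod_{B\text{ sharing a variable with }F}(1-\pi_B)^{-1}.$$
If $F$ indicates that $J$ occurs, the product is at most $2^{|J|}$. If $F$ is a term of a test, the product is at most $2e^{2\load(F)}$. By Markov's inequality, the test then fails with conditional probability at most $2/\Lambda\le\pi_\Phi$.
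\end{proof}

In particular, an event whose probability times $e^{2\load}$ is less than $1/\Lambda$ can be excluded by making its indicator a test. Every test below is attached to a vertex and involves only variables within distance $L+5$ of it, with at most $\Delta^6$ tests per vertex. We call such families \emph{local}. They satisfy the counting conditions of the lemma.

\subsection{The first partial colouring}\label{sec:first}

Apply Lemma~\ref{lem:LLL} to the design, with no forbidden sets. Include as tests the random variables whose means are the forecasts. We also require the following, for each inner vertex $v$ and each type $\tau$.
\begin{enumerate}[({D}.1)]
\item The untyped edges at $v$ are those whose ends have the same class, and there are at most $2\Delta/r$ of them.
\item For each of the weights $1$, $f(v,w)$ and $f(w,v)$, the sum over the edges $vw$ of type $\tau$ is within $5b/r$ of $1/(rN)$ times the sum over all edges $vw$.
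\item At most $2b/R$ edges of type $\tau$ join $v$ to vertices of any one index.
\end{enumerate}
Each fails with probability at most $\Delta^{-39L}$. This follows from Lemma~\ref{lem:kernels} and Hoeffding's inequality, applied first to the labels of the neighbours and then to the types. Fix the resulting design.

Next, \emph{offer} each item $j$ independently with probability $o_j$. Forbid two offers in one slot, two offers on one typed edge, and bicoloured cycles of offers. The probabilities in a slot sum to at most $2\eta$, and each is at most $k/\Delta$. So the load of $j$ is at most
$$o_j\Bigl(O(\eta)+\sum_{\ell\ge2}2^{2\ell}\cdot\Delta\cdot(2\eta)^{2\ell-2}\cdot k/\Delta\Bigr)=O(\eta\,o_j).$$
Consider a set of items in which the expected number of offers is at most $\mu$, where $\mu\ge\sqrt\Delta$. It has load $O(\eta\mu)$, and its number of offers deviates by more than $\mu/m^2$ with probability at most $2e^{-\mu/(3m^4)}$. An untyped edge has load $O(\eta k)$, and it has no offer with probability at most $e^{-k}$.

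Put $B=b/(rN)$. By Lemma~\ref{lem:LLL} we can avoid the forbidden sets, give every untyped edge an offer, and ensure the following for all inner $v$ and all types $\tau,\tau'$.
\begin{enumerate}[(i)]
\item The number of offers with colour in $P_{\tau'}$ on edges $vw$ of type $\tau$ with $f(v,w)>0$ is $\eta B\bigl(\sum_wf(v,w)/\Delta\pm2m^{-2}\bigr)$. The same holds with $f(w,v)$ in place of $f(v,w)$.
\item The untyped edges at $v$ carry at most $4kb/r$ offers with colour in $P_\tau$.
\item Each colour is offered at $O(\eta b)$ of the vertices joined to $v$ by edges of type $\tau$.
\end{enumerate}
In this application we again include the tests coming from the forecasts, with each $o_j$ replaced by the indicator that $j$ is offered, and with $1+L^{-2}$ replaced by $1+L^{-2}/2$. The factor $e^{2\load}$ is absorbed by this last change. So each of these tests ends with value at most $\Lambda^2\hat Z$.

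Colour each untyped edge by one of its offers. For an inner vertex $v$, let $E_v(\tau)$ be the number of edges at $v$ that have type $\tau$ or have just been coloured from $P_\tau$, minus $|P_\tau|$. These numbers sum to $0$, and each has absolute value at most $5kb/r$. The numbers $\max\{E_v(\tau)-E_v(\tau'),0\}/(rN)$ form a flow on the set of types, with net outflow $E_v(\tau)$ at $\tau$. By integrality of flows, there is an integer flow with the same net outflows and with
$$0\le A_v(\tau,\tau')\le10kB/r+1\le\eta B/m^2.$$

For each ordered pair $\tau\ne\tau'$, we accept some of the offers with colour in $P_{\tau'}$ on edges of type $\tau$. We want the number accepted at each inner vertex $v$ to be exactly
$$\Bigl\lfloor\eta B\Bigl(\sum_wf(w,v)/\Delta+\frac1{2m}\Bigr)\Bigr\rfloor+A_v(\tau,\tau').$$
By (i) and~\eqref{eq:flow}, this target is at least the number of such offers on edges coming from above, and at most the number on edges going down. So all targets can be met greedily, in order of decreasing height.

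This defines $\phi_1$, which is proper and acyclic. The first term of the target does not depend on $(\tau,\tau')$. Hence at each inner vertex, \emph{the degree in $G_\tau$ equals the number of free colours of $P_\tau$}. The corresponding equality for uncoloured edges persists during the sweep. Both numbers are initially $b-O(\eta b)$, and
\begin{equation}\label{eq:typeflow}
\sum_{w:\,vw\in G_\tau}\bigl(f(v,w)-f(w,v)\bigr)\ge0.8b/m.
\end{equation}
In particular, a pending vertex always has at least $0.8b/m$ uncoloured edges of each type, leading to leaves or to later vertices.

For inner $v$, let $W_v(c)$ indicate that $c$ is free at $v$, and let $\omega=1/b$. By (iii), (P.3) holds with error $O(\eta b)$, and the sums in (P.1) are $1+O(\eta)$. We make these sums exact in Section~\ref{sec:restore}.

\subsection{One step of the sweep}

Assume P($t$) and Q($t$). Apply (P.1) to a free slot of a pending vertex, keeping only the edges to leaves and later vertices. With (P.2), (P.3) and~\eqref{eq:typeflow}, this gives $W_v(c)\le2m$. Hence $x\le5m^2/b$.

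For a free slot $q$ of a pending, non-active vertex, let $p_q$ be the total weight of its available items. By (D.3), $p_q\le10m^2/R$. Let $\chi_q$ indicate that $q$ is used in step $t$. An \emph{elementary function} has the form
$$F=\one[S\subseteq\phi_{t+1}]\prod_{q\in Y}a_q(\chi_q).$$
Here $S$ is a proper set of available items, $Y$ is a set of such slots containing no item of $S$, $|S|+|Y|\le K^2$, and each $a_q$ takes values in $[0,2]$. Its \emph{estimate} is
$$k^{3\exc(S)}\prod_{j\in S}(1+\sqrt\delta)\,x(j)\prod_{q\in Y}\bigl((1-p_q)a_q(0)+p_qa_q(1)+\delta'\bigr),$$
for a suitable $\delta'=O^*(\delta/R)$. We extend estimates linearly.

\begin{lem}\label{lem:step}
Given a local family of non-negative combinations of elementary functions, the uncoloured edges at $\Sigma_t$ can be coloured by available items so that $\phi_{t+1}$ is proper and acyclic, and each combination is at most $\Lambda^3$ times its estimate.
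\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:LLL} three times. We first describe the three experiments, and then the tests that control the given combinations.

\medskip\noindent\emph{S.1: Groups.}
For each active vertex and each type, split the uncoloured edges uniformly at random into $g$ parts of nearly equal size. Independently split the free colours into parts of the same sizes. Corresponding parts form a \emph{group}. Let $x'(e,c)=g\,x(e,c)$ if $e$ and $c$ lie in the same group, and let $x'(e,c)=0$ otherwise.

By (P.3), two free colours of one type at an active vertex satisfy $\sum_ex(e,c)x(e,c')\ge0.7/(mb)$. By Hoeffding's inequality, which also holds for sampling without replacement, each of the following fails with probability at most $\exp(-\Delta^{1-o(1)})$. So we can require them all.
\begin{itemize}
\item The weights $x'$ sum to $1\pm\delta$ at each edge and each colour of a group.
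\item In a group with $n'$ colours, any two colours satisfy $\sum_ex'(e,c)x'(e,c')\ge1/(m^3n')$.
\item In each slot $q$ as above, the weights $x'$ sum to $p_q\pm\delta/R$.
\end{itemize}

View a group as a weighted bipartite graph between its $n'$ edges and its $n'$ colours. We claim that every set $U$ of at most $n'$ of its vertices has boundary weight at least $|U|/(20m^3)$. If the two sides of $U$ differ in size by at least $|U|/4$, this follows from the first condition. Otherwise, at least $3|U|/8$ colours lie in $U$, and at least $3n'/8$ lie outside. Sum the second condition over these pairs. Each path $c,e,c'$ in the sum crosses the boundary, and the claim follows.

\medskip\noindent\emph{S.2: Offers.}
Offer each available item $j$ independently with probability $kx'(j)$. Forbid all conflicts, and all pairs of items in a slot of a non-active vertex. We claim that
\begin{equation}\label{eq:load}
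\begin{gathered}
\text{every edge and every slot has load at most $\delta$,}\\
\text{and every slot of a non-active vertex has load at most $\delta/R$.}
\end{gathered}
\end{equation}
Call $2kx'(j)$ the \emph{mass} of $j$, and give a set the product of the masses of its items. Each item has mass at most $g^2/(2b)$. The masses on an edge or in a slot sum to at most $g^2$. In a slot of a non-active vertex they sum to at most $g^2/R$.

By (Q.4), the simple conflicts contribute at most a third of the bounds in~\eqref{eq:load}. A conflict of size $1$ that is not simple joins the ends of a long arm. By (Q.1), these contribute at most $\sqrt\Delta\,g^2/b$, which is negligible. It remains to prove the following for each available item $j=(vw,c)$, where $v$ is active: the sets $J\setminus\{j\}$, over all other forbidden sets $J\ni j$, have total mass at most $\delta/(3g^2)$. Pairs in a slot contribute at most $g^2/R$, so we turn to conflicts.

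Fix the second colour $d$ of the cycle. A \emph{move} starts at a free slot of colour $c$ or $d$, takes an available item in that slot, and follows the arm in colours $c,d$ at its other end. It finishes at the free slot where that arm stops. The moves from a slot have total mass at most $g^2$, and at most $g^2/R$ if its vertex is not active. By (Q.3), the moves from a slot of an active vertex that finish at an active vertex have total mass at most $g^2/\sqrt R$. So two consecutive moves have total mass $O(g^4/\sqrt R)$. Consequently, the sequences of moves from any slot have total mass $O(g^2)$, and the non-empty sequences from a non-active vertex have total mass $O(g^4/R)$.

The cycle of a conflict $J\ni j$ with $|J|\ge2$ follows the $(c,d)$-arm at $w$, makes $|J|-2$ moves, and then takes an item to the end of the $(c,d)$-arm at $v$. This last item is determined, so it contributes a factor of at most $g^2/b$. By (Q.2), one of the two arms is special for at most $2\Delta/\sqrt R$ colours $d$. These colours contribute $O(g^4rN/\sqrt R)$.

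For every other $d$, the arm at $w$ is not long and ends at a non-active vertex. If $|J|=2$, the second item must have an active end, so it contains $v$ and $J$ is simple. The conflicts with $|J|\ge3$ contribute $O(g^6rN/R)$ in total. As $R$ is a large power of $N$, this proves~\eqref{eq:load}.

By Chernoff's inequality and Lemma~\ref{lem:LLL}, we can avoid all forbidden sets and require two further properties in each group. Every vertex of the group is in $(1\pm2\delta)k$ offers. Every set $U$ with $|U|\le n'$ has at least $k|U|/(40m^3)$ offers on its boundary. For the second property, the test is the sum over $U$ of the indicators of failure. By~\eqref{eq:load}, its bound in Lemma~\ref{lem:LLL} is at most
$$\Lambda\sum_{u\ge1}(2\Delta)^ue^{2\delta u}e^{-ku/(160m^3)}<1.$$

\medskip\noindent\emph{S.3: Matchings.}
Put $\theta=80m^3\delta$. In each group, the offers support a fractional perfect matching with all values $(1\pm\theta)/k$. Indeed, the constant value $1/k$ has error at most $2\delta$ at each vertex, and the errors on the two sides have equal sums. Correcting them is a flow problem with capacity $\theta/k$ in either direction on each offer. The bound on boundaries is its cut condition.

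By Birkhoff's theorem, there is a random perfect matching with these marginals. Choose one independently in each group. This colours all remaining edges at $\Sigma_t$. Since no forbidden set was offered, $\phi_{t+1}$ is proper and acyclic for every outcome.

\medskip\noindent\emph{The tests.}
Let $F$ be elementary, and order the slots of $Y$. Call a slot \emph{private} if it has exactly one offer, and the active end of that offer differs from those of the items of $S$ and those of the offers in earlier private slots. Define
$$a_q^*=\begin{cases}a_q(0)&\text{if $q$ has no offer,}\\(1-1/k)a_q(0)+a_q(1)/k+2\theta/k&\text{if $q$ is private,}\\2&\text{otherwise.}\end{cases}$$
Let $\gamma(S)$ be $|S|$ minus the number of groups that contain an item of $S$. As the groups are independent, the mean of $F$ in S.3 is at most
$$F_2=\one[S\text{ is offered}]\,\bigl((1+\theta)/k\bigr)^{|S|}\,k^{\gamma(S)}\prod_{q\in Y}a_q^*.$$

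In S.2, expose the slots of $Y$ in order. Given the earlier slots, $q$ has exactly one offer with probability $kp'+O(k^2p'^2)$, where $p'=p_q\pm\delta/R$. It has several offers with probability $O(k^2p'^2)$, and a single non-private offer with probability at most $\Delta^{-1+o(1)}$. By~\eqref{eq:load}, $e^{2\load(F_2)}\,\E F_2$ is therefore at most
$$F_1=k^{\gamma(S)}\prod_{j\in S}\bigl(1+O^*(\delta)\bigr)x'(j)\prod_{q\in Y}\bigl((1-p_q)a_q(0)+p_qa_q(1)+\delta'\bigr).$$

In S.1, the probability that every item of $S$ lies within a group is at most $((1+\delta)/g)^{|S|}$. An active vertex with $\mu\ge3$ items of $S$ contributes at most $\mu\le3(\mu-2)$ to $\gamma(S)$. One with two items contributes $1$ with conditional probability at most $2/g$, and $0$ otherwise. Since $k/g\le\delta$, the mean of $F_1$ is at most the estimate of $F$.

We use the combinations of the functions $F_1$, $F_2$ and $F$ as tests in S.1, S.2 and S.3 respectively. Each application loses a factor $\Lambda$.
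\end{proof}

\subsection{Restoring the weights}\label{sec:restore}

After step $t$, multiply $W_w(c)$ by $V_q=(1-\chi_q)/(1-p_q)$ for each slot $q=(w,c)$ as above. Consider a local family of sums
$$\sum_ia_i\prod_{q\in Y_i}V_q,$$
where the sets $Y_i$ are disjoint and have size at most $2$, $0\le a_i\le\Delta^{-1/2}$, and $\sum_ia_i=O(1)$. We claim that Lemma~\ref{lem:step} lets us ensure that
\begin{equation}\label{eq:linear}
\sum_ia_i\prod_{q\in Y_i}V_q=\sum_ia_i+O^*(\delta/R).
\end{equation}

For the upper bound, use the combination obtained by summing the products of $K$ distinct terms, over all ordered choices. Its estimate is at most $((1+\delta')^2\sum_ia_i)^K$. Its $K$-th root is at least the left side of~\eqref{eq:linear} minus $O(K\Delta^{-1/2})$. Since $\Lambda^{3/K}\le1+\delta/R$, the upper bound follows.

The same argument gives $\sum_ia_i\chi_{q_i}\le\sum_ia_ip_{q_i}+O^*(\delta/R)$, where $q_i$ is the first slot of $Y_i$, and likewise for the second slots. Now
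$$\prod_{q\in Y_i}V_q\ge1-\sum_{q\in Y_i}\chi_q+\sum_{q\in Y_i}p_q-O^*(1/R)\sum_{q\in Y_i}\chi_q,$$
which gives the lower bound.

Apply~\eqref{eq:linear} to the sums in (P.3), divided by $b$. Each component of $G_\tau$ uses only two classes, so it contains an active vertex in at most $2R$ steps per level. A sum in (P.3) can therefore change in only $O^*(R)$ steps. Its total error stays $O^*(\delta)\,b\le\sqrt\delta\,b$, and (P.3) is preserved.

Apply~\eqref{eq:linear} also to the sums in (P.1). In a slot $q$ that stays free, the edges that stay uncoloured had total weight $1-p_q$, which the factor $V_q$ restores to $1$. So all the new sums are $1+O^*(\delta/R)$. Errors occur only within distance $2$ of an active vertex in $G_\tau$. We now remove them.

Rescale $\omega$ so that each uncoloured edge has total weight $1$. Let $\epsilon(u,c)$ be $1$ minus the resulting weight of the free slot $(u,c)$, and let $\epsilon_0$ be the largest $|\epsilon(u,c)|$. Fix a type, and let $n_u\ge0.8b/m$ be the number of free colours of that type at the pending vertex $u$. This is also the number of its uncoloured edges of that type, so $\sum_c\epsilon(u,c)=0$.

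For each unordered pair $\{c,c'\}$ of colours of this type, we add an amount $\xi(e)$ to $x(e,c)$ and subtract it from $x(e,c')$. This preserves the sums on edges. At each pending vertex $u$ where both colours are free, we require
\begin{equation}\label{eq:demand}
\sum_{e\ni u}\xi(e)=\frac{\epsilon(u,c)-\epsilon(u,c')}{n_u}.
\end{equation}
Summing over $c'$ shows that this makes every slot exact.

Put $D_u=W_u(c)W_u(c')$. On each uncoloured edge $uw$ of this type with $f(u,w)>0$, take
$$\xi(uw)=\lambda_u\,f(u,w)\,D_uD_w/b^2.$$
Take $\xi=0$ on the other edges, and $\lambda_u=0$ if $D_u=0$. Equation~\eqref{eq:demand} determines the remaining $\lambda_u$ in order of decreasing height. By (P.3) and~\eqref{eq:typeflow}, the sum $\sum_wf(u,w)D_w$ is at most $2b$, and it exceeds $\sum_vf(v,u)D_v$ by at least $b/(2m)$. Hence
$$|\lambda_u|\le6m^2\max_{d}|\epsilon(u,d)|+\Bigl(1-\frac1{4m}\Bigr)\max_{v}|\lambda_v|,$$
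where $v$ ranges over the pending neighbours of $u$ in $G_\tau$ with $f(v,u)>0$. So $|\lambda_u|\le24m^3\epsilon_0$ everywhere. As all values of $W$ are at most $3m$, summing over $c'$ shows that $b\,\omega(uw,c)$ changes by $O^*(\max|\lambda_u|)$, the maximum being over the pairs of colours.

Applied to the initial weights of Section~\ref{sec:first}, this correction changes $b\,\omega$ by $O^*(\eta)$ and establishes P($1$). After step $t$ we have $\epsilon_0=O^*(\delta/R)$, and errors occur only near the height of that step. Each edge descends by at most $1$. So at depth $H$ below that height, the change in $b\,\omega$ is
$$O^*(\delta/R)\,\bigl(1-1/(4m)\bigr)^{H}.$$
A component of $G_\tau$ is affected by at most $2R$ steps per level. Summing the geometric series, the total change in $b\,\omega(e,c)$ over the whole sweep is $O^*(\delta)\le\sqrt\delta$. This proves P($t+1$).

\subsection{Control of the statistics}

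Fix a statistic $Z=\sum_ia_i\one[S_i\subseteq\phi_t]$. For $s\le t$ and an item $j=(vw,c)$, define $Y_s(j)$ just before step $s$ as follows. It is $1$ if $j\in\phi_s$. It is $W_v(c)W_w(c)/b$ if $vw$ is uncoloured, high and of the type of $c$. Otherwise it is $0$. A value $0$ stays $0$ up to time $t$. Put $Y_s(S)=\prod_{j\in S}Y_s(j)$.

Suppose that $S$ is proper, $s<t$ and $Y_s(S)>0$. Let $S'$ be the set of items of $S$ that are available in step $s$. Then $Y_{s+1}(S)$ is a constant times $\one[S'\subseteq\phi_{s+1}]\prod_qV_q$, where $q$ ranges over the slots with $p_q>0$ of the other items of $S\setminus\phi_s$. As $S$ is proper, this is a multiple of an elementary function. By (P.2), its estimate is at most
$$Y_s(S)\;k^{3\exc(S')}(1+\sqrt\delta)^{2|S'|}\prod_q(1+\delta').$$

Each item is available in at most one step, and $\exc$ is superadditive on disjoint sets. Each slot can have $p_q>0$ in only $O^*(R)$ steps. All these steps are determined by the design. So the loss in step $s$ is bounded by a factor $\ell_s(S)\ge1$ that depends only on the design, and
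$$\prod_s\ell_s(S)\le k^{3\exc(S)}(1+L^{-2}/2)^{|S|}.$$
Define
$$Z_s=\sum_ia_i\,Y_s(S_i)\prod_{s\le s'<t}\ell_{s'}(S_i).$$
The tests of Section~\ref{sec:first} give $Z_1\le\Lambda^2\hat Z$. Including $Z_{s+1}$ among the combinations in Lemma~\ref{lem:step} gives $Z_{s+1}\le\Lambda^3Z_s$. Moreover, $Z_{s+1}\le Z_s$ unless some active vertex lies within distance $L+4$ of the root. That happens in at most $30mL(r+1)R$ steps. By the choice of $K$,
$$Z\le Z_t\le\Lambda^{2+90mL(r+1)R}\,\hat Z\le2^K\hat Z.$$
This proves Lemma~\ref{lem:sweep}.\qed

\medskip
Finally, apply Lemma~\ref{lem:sweep} to the family from Lemma~\ref{lem:stats}. By induction, P($t$) and Q($t$) hold at every step. Every edge has an inner end, so the sweep ends with an acyclic edge colouring of the extended graph using $\Delta$ colours. Its restriction to the original graph proves Theorem~\ref{thm:main}.

\end{document}
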